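# Gan–Gross–Prasad Periods and Lower Bounds for Selmer Groups of Rankin–Selberg Products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the theta elements formed from Gan–Gross–Prasad cycles of tame conductor on definite unitary groups $U(n)\times U(n+1)$. Under a gap condition on the weights and a large image hypothesis, we prove that near the trivial character the square of the theta element divides the Fitting ideal of the Selmer group. This is the divisibility of the horizontal main conjecture that Euler systems do not give. We deduce an analogue of Kolyvagin's conjecture: if the Bloch–Kato Selmer group has dimension $2s$, then a derivative of order at most $s$ of a theta element is non-zero. In particular, the vanishing of the Selmer group implies the non-vanishing of the central $L$-value. The rank $n$ is arbitrary, and there is no local condition at $p$.

## 1. Introduction

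### 1.1. Motivation

Jetchev [Jet14] proved distribution relations for the special cycles of Gan, Gross and Prasad on $U(2,1)\times U(1,1)$, with the aim of extending Kolyvagin's method to the Bloch–Kato conjecture for Rankin–Selberg products. Upper bounds on Selmer groups have since been obtained for $U(n)\times U(n+1)$ by Liu, Tian, Xiao, Zhang and Zhu [LTXZZ], by Lai and Skinner [LS], and in Iwasawa theory by Liu, Tian and Xiao [LTX].

Such bounds say nothing if the special cycles vanish, and they leave open whether the bound is sharp. For $GL_2$, these two questions are Kolyvagin's conjecture (see [Zha14]) and the Eisenstein divisibility of the main conjecture. For general cuspidal pairs with $n\ge2$ we know of no result in the literature on either. This article treats both in root number $+1$, where the special cycles are zero-dimensional.

### 1.2. Main results

**Representations.** Let $E/F$ be a CM extension of a totally real field, with conjugation $c$. Fix a prime $p$ and an isomorphism $\overline{\mathbf Q}_p\cong\mathbf C$. For $m=n,n+1$, let $\Pi_m$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_m(\mathbf A_E)$. At each complex embedding its parameter is a sum of characters $(z/\bar z)^x$, and we call the $x$ its exponents.

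Put $\Pi=\Pi_n\times\Pi_{n+1}$ and let $\varepsilon(\Pi)$ be its root number. Let $V$ be the Galois representation with $L(V,s)=L(s+\frac12,\Pi)$, so that $V^c\cong V^*(1)$. It is defined over a finite extension $L/\mathbf Q_p$ with integers $\mathcal O$, and $\overline V$ denotes its reduction. We assume throughout:

- **(W)** At every embedding, the exponents $x_i$ of $\Pi_{n+1}$ and $y_i$ of $\Pi_n^\vee$ satisfy $x_1>y_1>x_2>\dots>y_n>x_{n+1}$, and consecutive terms differ by at least $3/2$.
- **(H1)** $\mu_p\not\subset E$, and $\overline V$ is absolutely irreducible on $G_{E(\mu_{p^\infty})}$.
- **(H2)** Some element of $G_{E(\mu_p)}$ acts on $\overline V$ by a scalar different from $1$.
- **(H3)** $V\not\cong V^c$.

**Horizontal families.** Fix a non-principal ultrafilter on $\mathbf N$. The words "almost all $j$" and all limits over $j$ refer to it. Write $|v|$ for the norm of a prime.

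**Definition 1.1 (Direction).** Let $\mathcal P$ be a set of primes of $E$ split over $F$. A *direction in $\mathcal P$* is a sequence of primes $v_j\in\mathcal P$ with $|v_j|\equiv1 \bmod p^j$, together with homomorphisms $\lambda_j:\mathbf A_E^\times/E^\times\mathbf A_F^\times\to\mathbf Z/p^j$, such that:

1. $\lambda_j$ is unramified outside $v_j\bar v_j$ and is surjective on inertia at $v_j$;
2. each fixed place of $E$ splits completely in the field cut out by $\lambda_j$, for almost all $j$;
3. each fixed character of $G_E$ of $p$-power order, unramified above $p$, is trivial at $v_j$ for almost all $j$.

A *family* is a $g$-tuple of directions whose $j$-th primes lie over distinct places of $F$.

Given a family, put $\Delta_j=(\mathbf Z/p^j)^g$ and $\Lambda_j=\mathcal O[\Delta_j]$. This is a quotient of $\Lambda=\mathcal O[[t_1,\dots,t_g]]$. By compactness, any sequence of elements of the $\Lambda_j$ has a limit in $\Lambda$. Put $\widehat\Lambda=\overline{\mathbf Q}_p[[t_1,\dots,t_g]]$.

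The dual Selmer groups of $V$ over the ring class fields with groups $\Delta_j$ have a limit $X(V)$, a finitely generated $\Lambda$-module (§5.2). If $\varepsilon(\Pi)=1$, the special cycles give elements $\theta_j\in\Lambda_j$ with limit $\theta\in\Lambda$ (§3.3). The value $\theta_j(\chi)$ at a character of $\Delta_j$ is a Gan–Gross–Prasad period of $\Pi\otimes\chi$, so its square is a normalization of $L(\frac12,\Pi\otimes\chi)$.

In §4.2 we construct a Chebotarev set $\mathcal P$ of positive density for which the following two theorems hold.

**Theorem 1.2 (Horizontal Divisibility).** *Suppose that $\varepsilon(\Pi)=1$. For every family in $\mathcal P$,*
$$\operatorname{Fitt}_\Lambda X(V)\subset\theta^2\widehat\Lambda .$$

**Theorem 1.3 (Non-vanishing).** *Suppose that $r=\dim H^1_f(E,V)$ is even. Then $\varepsilon(\Pi)=1$, and there is a direction in $\mathcal P$ for which*
$$\theta\neq0\qquad\text{and}\qquad 2\operatorname{ord}_{t=0}\theta\le r .$$
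*In particular, $L(\frac12,\Pi\otimes\chi)\ne0$ for infinitely many ring class characters $\chi$ of $p$-power order.*

**Corollary 1.4.** *If $H^1_f(E,V)=0$, then $L(\frac12,\Pi)\neq0$. If $\varepsilon(\Pi)=-1$, then $\dim H^1_f(E,V)$ is odd.*

*Remark 1.* Let $f_1,f_2$ be non-CM newforms of trivial character and of the same weight $k\geq 4$, with no conjugate of $f_1$ a twist of $f_2$. Let $\chi_1$ be a ring class character with $\chi_1^2\ne1$. By [NT21] and the open image theorems, the hypotheses hold for $\Pi_n=(\mathrm{Sym}^{n-1}f_1)_E$ and $\Pi_{n+1}=(\mathrm{Sym}^nf_2)_E\otimes\chi_1$, for all large $p$.

*Remark 2.* Condition (W) says that $s=3/2$ is also critical. It excludes the trivial coefficient system, which is the case treated in [Jet14], [LTXZZ] and [LTX]. We do not prove the opposite divisibility, nor the non-vanishing of the positive-dimensional cycles in root number $-1$.

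*Remark 3.* Conjectures on orders of vanishing of theta elements go back to Mazur and Tate [MT87] and to Darmon [Dar92]. Limits over auxiliary primes appear in work of Sweeting [Swe] and of Kriz and Nordentoft [KN]. Tame ring class deformations, with Frobenius elements chosen so that Selmer classes do not deform, are the basis of the $p$-converse for elliptic curves announced in [OA26] and explained in [BT26]. Section 5 is a several-variable form of that idea.

*Remark 4.* The use of non-tempered forms to produce Selmer classes follows Bellaïche and Chenevier [BC09] and Skinner and Urban [SU06], who treat standard $L$-functions. What is new here is the way the $L$-function enters. We restrict a non-tempered form to a smaller unitary group. The restriction is non-zero for an elementary reason, and a branching law of the kind predicted in [GGP20] forces $\Pi$ to appear. The resulting period survives under congruences with tempered forms. These congruences also involve the Selmer group of $V(-1)$, which we remove by using that $\theta^2$ is a square.

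### 1.3. Outline of the article

Section 2 recalls what we need about automorphic forms. Section 3 proves a local distribution relation and defines the theta elements. Section 4 constructs the non-tempered form and its period. Section 5 studies Selmer groups in families. Section 6 proves the main congruence, and Section 7 deduces the theorems.

## 2. Definite Unitary Groups and Periods

Below, $S$ is a finite set of places containing those above $p\infty$ and those where the fixed data ramify. We enlarge $S$ and $L$ when needed. A ring class character is viewed as a character of $U(1)$ through $z\mapsto z/\bar z$, and of any unitary group through the determinant.

### 2.1. Parameters

We use the endoscopic classification [Mok15, KMSW], whose remaining inputs are supplied by [AGIKMS] and [HD26]. For non-generic parameters on definite groups we use [CZa, §7] and [CZb].

An automorphic representation of a definite unitary group in $N$ variables has a parameter $\Psi=\boxplus\,\Psi_i[k_i]$. Here $\Psi_i$ is cuspidal and conjugate self-dual, and $\Psi_i[k]=\Psi_i|\cdot|^{(k-1)/2}\boxplus\dots\boxplus\Psi_i|\cdot|^{(1-k)/2}$. The parameter is *generic* if all $k_i=1$.

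The part of the spectrum with parameter $\Psi$ is the sum of those $\otimes\pi_v$, with $\pi_v$ in the local packets, whose characters satisfy $\prod_v\eta_v=\varepsilon_\Psi$. These are characters of a group generated by signs $s_i$, one for each summand. The value $\eta_v(\prod s_i)$ is the invariant of the local hermitian space. The character $\varepsilon_\Psi$ is built from the root numbers $\varepsilon(\frac12,\Psi_i\times\Psi_{i'}^\vee)$ with $k_i\not\equiv k_{i'}\bmod 2$. We use these properties of local packets (see also [Mœg09], [MR]).

- **(a)** At a split place the packet consists of the representation with Langlands parameter $\Psi_v$.
- **(b)** The packet contains the associated $L$-packet, with the pulled back characters. If $\Psi_v=\Psi'\oplus\Psi''\oplus(\Psi')^{c\vee}$, it contains the constituents of the representations induced from $\Psi'$ and the packet of $\Psi''$, with compatible characters.
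- **(c)** At a real place with regular exponents, the packet contains a representation of the compact group. If $k_i=1$ and $\Psi_i$ has even rank, then $\eta_v(s_i)$ is $-1$ raised to the sum of the positions of the exponents of $\Psi_i$ among those of $\Psi$.
- **(d)** The restriction of $\Psi_v$ to inertia depends only on the Bernstein component of $\pi_v$.

The root numbers above are products of signs over the non-split places. So twisting one summand by a ring class character that is trivial at those places does not change the multiplicity formula.

Let $\rho_\Psi$ be the Galois representation attached to $\Psi$ if its exponents are integers, and to $\Psi|\cdot|^{1/2}$ otherwise. Frobenius elements are geometric. Local-global compatibility holds at all places, and the $\Psi_i$ are tempered everywhere [Car12, Car14].

### 2.2. Periods

Let $H\subset G$ be the groups of totally definite spaces of dimensions $N-1$ and $N$. We use forms valued in fixed algebraic representations of $G$ and $H$ with a non-zero $H$-invariant pairing. We view them as complex or as $p$-adic forms in the usual way. For a neat level $K_H$, put
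$$P(\varphi,f)=\sum_{h\in H(F)\backslash H(\mathbf A_f)/K_H}(\varphi(h),f(h)).$$

Let $\pi$ and $\sigma$ have generic parameters. The Ichino–Ikeda formula [BPCZ] states that
$$P(\varphi,f)P(\varphi',f')=\kappa_0\,\frac{L(\frac12,\pi\times\sigma)}{L(1,\pi,\mathrm{Ad})L(1,\sigma,\mathrm{Ad})}\prod_v\alpha_v(\varphi_v\otimes f_v,\varphi'_v\otimes f'_v)\tag{2.1}$$
for $\varphi\otimes f\in\pi\otimes\sigma$ and $\varphi'\otimes f'\in\pi^\vee\otimes\sigma^\vee$. The constant $\kappa_0\ne0$ depends only on measures and on the numbers of summands. The local invariant form $\alpha_v$ equals $1$ on normalized spherical vectors. It is non-zero exactly when there is a non-zero $H_v$-invariant functional. Such a functional is unique up to scalars, and exists at every split place.

Conjugating matrix entries in an orthogonal basis gives an automorphism $g\mapsto\bar g$ of $G$ and $H$ that takes representations to their contragredients. Put $\bar\varphi(g)=\varphi(\bar g)$. Then $P(\bar\varphi,\bar f)=P(\varphi,f)$, so (2.1) also computes $P(\varphi,f)^2$.

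**Lemma 2.1.** *Let $\sigma$ have generic parameter $A\boxplus C$, with $C$ possibly empty. Let $f\in\sigma$ and $f'\in\sigma^\vee$ be spherical outside $S$. Let $\chi_0$ be a ring class character, trivial at $S$ and ramified at a set $R$ of split places. Fix an unramified tempered representation $\pi_R$ of $G(F_R)$.*

*There are $g,g'\in G(F_R)$, forms $f_1,f_1'$ on $H$, and $\kappa\neq0$ such that*
$$P(\varphi,f)P(\varphi',f')\,L(\tfrac12,\pi\times A\chi_0)=\kappa\,P(g\varphi,f_1)P(g'\varphi',f'_1)\,L(\tfrac12,\pi\times A).$$
*This holds for all $\pi$ of generic parameter with component $\pi_R$, and all $\varphi,\varphi'$ that are spherical wherever $\chi_0$ is non-trivial. If $f'=\bar f$, one can take $g'=\bar g$ and $f_1'=\bar f_1$.*

*Proof.* There is an automorphic $\sigma_1$ with parameter $A\chi_0\boxplus C$ that agrees with $\sigma$ wherever $\chi_0$ is trivial. Take $f_1\in\sigma_1$ and $f'_1\in\sigma_1^\vee$ equal to $f,f'$ at $S$ and spherical outside $S\cup R$. Choose their components at $R$, and $g,g'$, so that the local factors at $R$ are non-zero. Now compare (2.1) for $\sigma$ and $\sigma_1$. ∎

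### 2.3. Recognizing a summand

**Lemma 2.2.** *Let $\Psi$ be a parameter of rank $N$. Let $X$ be conjugate self-dual and cuspidal of rank $x$, with regular exponents congruent to those of $\Psi$ modulo $\mathbf Z$. Assume:*

1. *the Satake parameters of $X$ are among those of $\Psi$ at a set of primes of density one;*
2. *at some place where $X$ is unramified, an inertia element $\tau$ acts on $\Psi$ with eigenvalues $1$ ($x$ times) and $\zeta$ ($N-x$ times), where $\zeta$ has order greater than $N-x$.*

*Then $X[1]$ is a summand of $\Psi$.*

*Proof.* By [PT15, Theorem 1.7], there is a prime $p'$ at which the Galois representations of $X$ and of all the $\Psi_i$ are irreducible. Indeed, that theorem applies to a density one subset of the primes whose Frobenius in a large CM Galois field is complex conjugation. We work at $p'$ and let $M$ be the space of $\rho_\Psi$.

Let $\mathcal G$ be the Zariski closure of the image of $\rho_\Psi\oplus\rho_X$. Let $\mathcal N$ be the closed normal subgroup generated by the semisimple part of $\tau$. It is reductive and acts trivially on $\rho_X$. By (2), the invariants of that semisimple part in $\wedge^kM$ form the $k$-th exterior power of its invariants in $M$. Intersecting over conjugates gives $(\wedge^kM)^{\mathcal N}=\wedge^k(M^{\mathcal N})$.

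By (1), $\det(T-\rho_X(g))$ divides $\det(T-gu\mid M)$ for $g\in\mathcal G$ and $u\in\mathcal N$. Apply the Reynolds operator in $u$. We find that $\det(T-\rho_X(g))$ divides $\det(T-g\mid M^{\mathcal N})$. Since $\dim M^{\mathcal N}\le x$, we get $M^{\mathcal N}\cong\rho_X$. By irreducibility, $X$ is one of the $\Psi_i$, and (2) forces $k_i=1$. ∎

## 3. Local Distribution Relations

In §§3.1–3.2, $K$ is a local field with integers $\mathfrak o$, uniformizer $\varpi$, and residue field of order $q$ prime to $p$. We write $G=GL_N(K)$ and $H=GL_{N-1}(K)$.

Fix $0\le m<N$, with $N$ even or $m=0$. Let $P_0\subset G(\mathfrak o)$ be the upper triangular parahoric subgroup of type $(m,N-m)$. Let $P_1$ be the kernel of the determinant modulo $\varpi$ of the second block. For $1\leq i\le m$, let $U_i$ be $q^{-i(N-i+1)/2}$ times the Hecke operator of $\mathrm{diag}(\varpi1_i,1_{N-i})$ at level $P_0$ or $P_1$.

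### 3.1. The operator $\xi$

Let $\pi$ and $\sigma$ be irreducible unramified representations of $G$ and $H$, not necessarily generic, with spherical vectors $\varphi^0,f^0$. Let $\alpha_i$ be $q^{-1/2}$ times the Satake parameters of $\pi$, and let $\beta_k$ be the Satake parameters of $\sigma$. For a symmetric polynomial $Q$ in $m$ variables, $Q(U)$ is obtained by substituting $U_i$ for the $i$-th elementary symmetric function.

For $m=0$, the next result is a form of the split tame norm relation (compare [LS]).

**Proposition 3.1.** *There is $\xi\in\mathcal O[G]$, independent of $\pi$ and $\sigma$, that takes $P_1$-fixed vectors to $H(\mathfrak o)$-fixed vectors and has the following property. For every $H$-invariant functional $\ell$ on $\pi\otimes\sigma$,*
$$\ell(\xi Q(U)\varphi^0\otimes f^0)=E_Q\cdot\ell(\varphi^0\otimes f^0),$$
*where $E_Q$ is the Laurent polynomial*
$$E_Q=\sum_{|I|=m}Q(\alpha_I)\,\frac{\prod_{l\notin I}\prod_k(1-\alpha_l\beta_k)}{\prod_{i\in I,\,l\notin I}(1-\alpha_l/\alpha_i)} .\tag{3.1}$$

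*Proof.* Fix an additive character $\psi_0$ of conductor $\mathfrak o$. For $x\in K^i$, let $n_i(x)$ be the unipotent matrix with $x$ above the diagonal in column $i+1$. Let $e_i$ be the average of $\psi_0(-x_i)n_i(x)$ over $x\in\varpi^{-c_i}\mathfrak o^i$. Choose $c_{m+1},c_{m+2},\ldots\geq1$ successively, so that $e_{i-1}\cdots e_{m+1}$ takes $P_1$-fixed vectors to vectors of principal level $\varpi^{c_i}$.

Let $W'$ be the spherical Whittaker function with parameters $\beta$. For a Whittaker function $W$ on $G$, put
$$Z_i(W)=\int_{N_i\backslash GL_i}W(h)W'(h)|\det h|^{s-\frac12-(N-1-i)}dh .$$
On $GL_i$, the operator $e_i$ multiplies $W$ by the characteristic function of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $\varpi^{c_i}$. For $W$ of principal level $\varpi^{c_i}$, the Iwasawa decomposition therefore gives
$$Z_i(e_iW)=(q^i-1)^{-1}q^{-i(c_i-1)}Z_{i-1}(W).$$

Let $J\subset H(\mathfrak o)$ be the preimage of the group generated by $GL_m(\mathbf F_q)$ and the upper unipotent matrices. Its index is $\prod_{i=m+1}^{N-1}(q^i-1)$. We have $J=GL_m(\mathfrak o)J^+$, with $J^+$ normal of pro-order prime to $p$. Let $e_{J^+}$ be the average over $J^+$, and put
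$$\xi_{\psi_0}=q^{\sum i(c_i-1)}\sum_{h\in H(\mathfrak o)/J}h\,e_{J^+}e_{N-1}\cdots e_{m+1}.$$
These $e_i$ commute with $GL_m(\mathfrak o)$. Hence $\xi_{\psi_0}$ takes $P_1$-fixed vectors to $H(\mathfrak o)$-fixed vectors, and $Z_{N-1}(\xi_{\psi_0}W)=Z_m(W)$.

Take $W=Q(U)W^0$, with $W^0$ spherical. For a partition $\mu$ with at most $m$ parts,
$$s_\mu(\alpha)=\sum_{|I|=m} s_\mu(\alpha_I)\prod_{i\in I,\,l\notin I}(1-\alpha_l/\alpha_i)^{-1}.$$
By the Casselman–Shalika formula and Pieri's rule, $Q(U)$ multiplies the $I$-th term by $Q(\alpha_I)$. Cauchy's identity then shows that $Z_m(W)/L(s,\pi\times\sigma)$ equals $E_Q$ at $s=\frac12$.

Both $g\mapsto\ell(g\varphi^0\otimes f^0)$ and the value at $s=\frac12$ of $g\mapsto Z_{N-1}(gW^0)/L(s,\pi\times\sigma)$ are Shintani functions with the same parameters. Such a function is determined by its value at $1$, for all parameters [MS96]. This proves the formula for $\xi_{\psi_0}$.

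Finally, $\xi_{\psi_0}$ has coefficients in an unramified extension $\mathcal O'/\mathcal O$. Its conjugates are the operators attached to other additive characters. Take $\xi=\mathrm{Tr}(z\xi_{\psi_0})$, where $z\in\mathcal O'$ has trace $1$. ∎

Let $\vartheta(g)={}^tg^{-1}$ and $d=\mathrm{diag}(\varpi1_m,1_{N-m})$. Put $\xi'=\vartheta(\xi)d$.

**Corollary 3.2.** *Assume that the $\alpha_i$ and $E_Q$ are $p$-adic units, that $Q$ has integral coefficients, and that $Q(U)$ has rank one on $\pi^{P_0}$. Let $\ell,\ell'$ be non-zero invariant functionals on $\pi\otimes\sigma$ and its contragredient. Normalize $\langle\varphi^0,\varphi'^0\rangle=1$, and take dual bases $\varphi,\varphi^\vee$ of the $P_0$-fixed vectors for the pairing $[G(\mathfrak o):P_0]\langle\,,\rangle$. Then*
$$\sum_\varphi\ell(\xi Q(U)\varphi\otimes f^0)\,\ell'(\xi'\varphi^\vee\otimes f'^0)=y^{-1}\ell(\varphi^0\otimes f^0)\,\ell'(\varphi'^0\otimes f'^0)$$
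*for a non-zero $y\in\overline{\mathbf Z}_p$ depending only on $\pi,\sigma,Q$.*

*Proof.* Put $\varphi_1=Q(U)\varphi^0$ and $\varphi'_1=Q(U)^td^{-1}\varphi'^0$. We have $dP_0d^{-1}=\vartheta(P_0)$ and $dU_i^td^{-1}=\vartheta(U_i)$. Apply Proposition 3.1 to $\pi^\vee\circ\vartheta$ and $\sigma^\vee\circ\vartheta$. This gives $\ell'(\xi'\varphi_1'\otimes f'^0)=E_Q\,\ell'(\varphi'^0\otimes f'^0)$.

The rank one operator $Q(U)$ corresponds to the tensor $\varphi_1\otimes\varphi_1'/y_1$, where $y_1=[G(\mathfrak o):P_0]\langle\varphi^0,\varphi'_1\rangle$. Now $y_1$ is the eigenvalue of the spherical Hecke operator $\mathrm{Tr}_{G(\mathfrak o)/P_0}\circ Q(U)^t\circ d^{-1}$, so it is integral. Take $y=y_1/E_Q^2$. ∎

### 3.2. Parahoric level

These levels are used in the Taylor–Wiles method [Tho12, §5]. We need non-generic representations as well.

**Lemma 3.3.** *Let $q\equiv1\bmod p$, and let $\chi$ be a character of $K^\times$ of $p$-power order, viewed on $P_0/P_1$. Let $\pi$ be irreducible. Suppose that $N_1$ Frobenius eigenvalues of its parameter reduce to $\bar d$ and the others to $\bar b\ne\bar d$. Below, $\rho_1$ and $\rho_2$ denote the corresponding parts of the parameter.*

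1. *Let $m=N_1$. Let $e$ be the projector onto the part where the eigenvalues of the first block all reduce to $\bar d$. Then $e\pi^{P_0,\chi}\ne0$ if and only if the parameter is $\rho_1\oplus\rho_2$ with $\rho_1$ and $\rho_2\otimes\chi^{-1}$ unramified. In that case the space is a line.*
2. *Let $m=N-1$. Let $e$ be the projector onto the part where the eigenvalue of the second block reduces to $\bar d$. If $e\pi^{P_0,\chi}\neq0$, then the parameter is $\rho_1\oplus\rho_2$ with $\rho_2$ unramified, and it has conductor at most one.*

*Proof.* The space $\pi^{P_0,\chi}$ is the corresponding isotypic space in the Jacquet module for $GL_m\times GL_{N-m}$ [MP96]. The $U_i$ act on it through the spherical Hecke algebra of $GL_m$. If it is non-zero, the cuspidal support of $\pi$ consists of characters.

Since $q\equiv1$, characters with different reductions are not linked. So $\pi=\pi_1\times\pi_2$ with irreducible factors. In (1), the part of the Jacquet module cut out by $e$ is $\pi_1\otimes\pi_2$, which gives the claim. In (2), $\pi_2$ enters whole into the first block, so it is spherical.

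In (2), the standard module with quotient $\pi$ also has a $P_1$-fixed vector. Its restriction to $G(\mathfrak o)$ is that of a generic representation of the same conductor. The theory of newforms bounds this conductor by one. ∎

### 3.3. Theta elements

Return to the global setting of §2.2. Let $\varphi\in\pi$ and $f\in\sigma$ be integral and spherical outside $S$. Given a family, let $\xi_j$ be the product of the operators $\xi$ with $m=0$ at its $j$-th primes. Define
$$\theta_j(\varphi,f)=P\big(\xi_j(\varphi\cdot[\lambda_j\circ\det]),f\big)\in\Lambda_j,\qquad\theta(\varphi,f)=\lim_j\theta_j(\varphi,f).$$
By Proposition 3.1, setting $t_i=0$ in $\theta_j$ gives the theta element of the smaller family multiplied by
$$\det\big(1-[\mathrm{Fr}_v]\,\mathrm{Fr}_v\mid\rho_\pi\otimes\rho_\sigma\big).\tag{3.2}$$
Here $v$ is the omitted prime, and $[\mathrm{Fr}_v]$ is its image in the smaller group.

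Suppose that $\varepsilon(\Pi)=1$. The local Gan–Gross–Prasad conjecture [BP15], the multiplicity formula and (W) give definite groups carrying representations with parameters $\Pi_{n+1}$ and $\Pi_n$ and with non-zero local invariant functionals. Choose $\varphi\otimes f$ on which all these functionals are non-zero. The element $\theta$ of the introduction is $\theta(\varphi,f)$.

## 4. A Non-Tempered Form with a Non-Zero Period

Among $\Pi_n$ and $\Pi_{n+1}$, let $A$ have odd rank $a$ and $B$ even rank $b$. Put
$$D=A^\vee,\qquad N=2a+b,\qquad\Psi_0=D[2]\boxplus B .$$
By (W), the exponents of $\Psi_0$ are distinct. We have $\rho_{\Psi_0}=\rho_B\oplus\rho_D\oplus\rho_D(1)$, and
$$\mathrm{Hom}(\rho_D,\rho_B)=V,\qquad\mathrm{Hom}(\rho_D(1),\rho_B)=V(-1).$$

### 4.1. Existence and restriction

**Proposition 4.1.** *There is a totally definite unitary group $G$ in $N$ variables with an automorphic representation $\pi_0$ of parameter $\Psi_0$.*

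*Proof.* We have $\varepsilon_{\Psi_0}(s_B)=\varepsilon_{\Psi_0}(s_D)=\varepsilon(\Pi)$. Write $\varepsilon(\Pi)=\prod\varepsilon_v$ over the places of $F$, using an additive character trivial on $\mathbf A_F$. At split places $\varepsilon_v=1$.

At a finite non-split place, $s\mapsto\varepsilon(\frac12,A_v\otimes B_v^{s=-1})$ is a character of the component group of $B_v$ [GGP12, Theorem 6.1]. By (b), we can choose a member of the packet with $\eta_v(s_B)=\varepsilon_v$.

At a real place choose the compact group. The exponents of $D[2]$ come in adjacent pairs, so (c) gives $\eta_v(s_B)=(-1)^{b/2}$. The sign $\varepsilon_v$ is $-1$ raised to the number of pairs in which an exponent of $D$ exceeds one of $B$. By interlacing, this number is $b(b\pm1)/2\equiv b/2\bmod2$. Hence $\prod_v\eta_v(s_B)=\varepsilon(\Pi)$.

It remains to adjust $s_D$. At an inert unramified place, $D_v$ has odd rank, so $\Psi_{0,v}=\Psi'\oplus1[2]\oplus(\Psi')^{c\vee}$. The element $s_B$ lies in the identity component of the centralizer. By (b), inducing the trivial representation of the anisotropic $U(2)$ gives a member with $\eta_v(s_B)=1$ and $\eta_v(s_D)=-1$. Using it if necessary, we get $\prod_v\eta_v=\varepsilon_{\Psi_0}$. The value at $s_Bs_D$ is $1$, so the local hermitian spaces come from a global one. ∎

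Fix $G$ and $\pi_0$, and let $H\subset G$ be the unitary group of a hyperplane.

**Proposition 4.2.** *There is an automorphic representation $\sigma$ of $H$, with generic parameter $A\boxplus C$, such that $P$ is non-zero on $\pi_0\otimes\sigma$. Moreover, some inertia element $\tau$ away from $p$ acts trivially on $\rho_A$ and $\rho_B$, and acts on $\rho_C$ by a scalar of prime order greater than $2N$ and different from $p$.*

*Proof.* At a split unramified place $v$ we have
$$\pi_{0,v}=(\delta_1\circ{\det}_2)\times\dots\times(\delta_a\circ{\det}_2)\times B_v,\qquad D_v=\delta_1\times\dots\times\delta_a .$$
Consider the Bernstein–Zelevinsky filtration [BZ77] of its restriction to $H_v$. The $k$-th piece is parabolically induced from $|\cdot|^{1/2}\pi_{0,v}^{(k)}$ and the Gelfand–Graev representation of $GL_{k-1}$. The only non-zero proper derivative of $\delta\circ\det_2$ is $\delta|\cdot|^{-1/2}$. This has two consequences.

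(i) The cuspidal support of every irreducible quotient of $\pi_{0,v}|_{H_v}$ contains $\delta_1,\dots,\delta_a$.

(ii) The piece $k=a+b$ is induced from $D_v$ and a Gelfand–Graev representation. So $\pi_{0,v}$ contains the character $(1,\dots,1,\omega_1,\dots,\omega_{a+b-1})$ of the Iwahori subgroup of $H_v$, for any tame characters $\omega_i$.

Choose distinct primes $\ell_0,\ell_1>2N$ different from $p$. Choose a split unramified place $w\nmid p$ with $|w|\equiv1\bmod\ell_0\ell_1$. Take $\omega_i=\omega\,\omega'^{\,i}$, where $\omega$ and $\omega'$ have orders $\ell_0$ and $\ell_1$. Let $\varphi\in\pi_0$ be a non-zero scalar-valued form transforming by the character in (ii) at $w$.

Since $G(F)$ is dense in $G(F_w)$, we have $\varphi(g)\ne0$ for some adele $g$ with $g_w=1$. The restriction of $g\varphi$ to $H$ is then non-zero, and has the same type at $w$. Let $\sigma^\vee$ be a constituent onto which it projects non-trivially.

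The inertial parameter of $\sigma^\vee_w$ is $1^a\oplus\bigoplus\omega_i$. Let $\tau$ map to an element of order $\ell_0$ in the residue field. By (i) and Lemma 2.2, the parameter of $\sigma$ is $A\boxplus C$. Since the $\omega_i$ are distinct, $C$ is generic and has no monodromy at $w$. ∎

### 4.2. The set $\mathcal P$

Take an element as in (H2), multiply it by a power of $\tau$, and let $\gamma_0$ be the prime-to-$p$ part of the product. Then $\gamma_0$ fixes $\mu_{p^\infty}$. It acts on $\rho_D$ and $\rho_B$ by scalars with distinct reductions $\bar d$ and $\bar b$. We choose the power of $\tau$ so that
$$\text{no eigenvalue of }\rho_C(\gamma_0)\text{ reduces to }\bar d^{-1}\text{ or }\bar b^{-1}.\tag{4.1}$$
This excludes fewer than $2N$ powers.

Let $E_1$ be the field cut out by $\mu_p$ and by the semisimplified reductions of $\rho_A,\rho_B,\rho_C$. We let $\mathcal P$ be the set of primes of $E$ outside $S$, split over $F$, whose Frobenius in $\mathrm{Gal}(E_1/E)$ is conjugate to $\gamma_0$.

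## 5. Selmer Groups in Horizontal Families

### 5.1. Constructing directions

Let $E^t$ be the maximal abelian pro-$p$ extension of $E$ unramified above $p$. Let $E_\infty$ be obtained from it by adjoining all $p$-power roots of all elements of $E^\times$. Put $\Gamma=G_{E_\infty}$. The extension $E_\infty/E(\mu_p)$ is pro-$p$, so $\gamma_0\in\Gamma$.

Let $\gamma\in\Gamma$ agree with $\gamma_0$ on $E_1$. Choose increasing finite $c$-stable sets $\Sigma_j$ of places that generate the class group and exhaust all places. Choose degree one primes $v_j$ whose Frobenius elements tend to $\gamma$. We take the convergence so fast that $v_j$ splits completely in the field of $p^j$-th roots of the $\Sigma_j$-units.

Class field theory gives a homomorphism $\lambda'_j:G_E\to\mathbf Z/p^j$ that is totally ramified at $v_j$, unramified elsewhere, and trivial at $\Sigma_j$. Then $\lambda_j=\lambda_j'-\lambda_j'^c$ defines a direction in $\mathcal P$. We say that it is *attached to $\gamma$*.

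**Lemma 5.1.** *Let $\rho$ be a semisimple Hodge–Tate representation of $G_E$, unramified almost everywhere and pure of weight $-1$. In a small enough open subgroup of $\Gamma$, the elements without eigenvalue $1$ on $\rho$ are dense.*

*Proof.* Let $\epsilon_p$ be the cyclotomic character. Consider the images of $\Gamma\subset G_{E(\mu_{p^\infty})}$ under $\rho\oplus\epsilon_p$. We first show that their abelian quotient is finite.

The Lie algebra of the image of $G_E$ is reductive, so it acts trivially on the Lie algebra of this quotient. But $G_E$ acts on $\mathrm{Gal}(E_\infty/E^t(\mu_{p^\infty}))$ through $\epsilon_p$. So this group has finite image. What remains is finite because the inertia groups outside any finite set generate an open subgroup of $\mathrm{Gal}(E^t/E)$.

Thus both images have the same connected Zariski closure $\mathcal G'$. It contains the derived group of the connected monodromy group $\mathcal G$. It suffices to show that a maximal torus of $\mathcal G'$ has no zero weight on $\rho$.

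Otherwise, for some weight $\mu$ of $\rho$, a multiple $M\mu$ extends to a character of $\mathcal G/\mathcal G'$. This gives a Hodge–Tate character of an open subgroup of the cyclotomic Galois group. Hence $M\mu=M'\epsilon_p$ for an integer $M'$. Purity gives $M=2M'$. Then $\mu$ has Hodge–Tate weight $\pm\frac12$, which is absurd. ∎

### 5.2. The modules $X(V')$

Let $V'$ be $V$ or $V(-1)$, with a stable lattice $T'$. Purity has two consequences. At places away from $p$ we have $H^1(E_w,V')=H^1_f(E_w,V')$. At places above $p$ we have $H^1_g=H^1_f$.

By (W), $V$ and $V(-1)$ have the same number of negative Hodge–Tate weights. The Greenberg–Wiles formula therefore gives
$$\dim H^1_f(E,V')=\dim H^1_f(E,V'^*(1)).\tag{5.1}$$
If $v$ or $\bar v$ lies in $\mathcal P$, then Frobenius acts on $\overline{V'}$ by a scalar other than $1$, and $|v|\equiv1\bmod p$. Hence
$$H^*(E_v,\overline{V'})=0 .\tag{5.2}$$

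Fix a family. For a finite $\Lambda_j$-module $Q$, let $G_E$ act on $Q$ through $\Delta_j$. For almost all $j$, the decomposition groups at $S$ act trivially on $Q$. Define $\mathrm{Sel}(T'\otimes Q)$ by two conditions. A class must be unramified outside $S$ and the primes of the family. At $w\mid p$, every functional $Q\to L/\mathcal O$ must send it into the image of $H^1_f(E_w,V')$.

By (H1) this functor is left exact. So there is a $\Lambda_j$-module $X_j(V')$, the usual dual Selmer group, with
$$\mathrm{Hom}_{\Lambda_j}(X_j(V'),Q)=\mathrm{Sel}(T'\otimes Q).$$
By (5.2), $X_j/t_iX_j$ is the corresponding module for the smaller family. In particular the number of generators is bounded. Write $X_j=\Lambda^e/N_j$, and put $X(V')=\Lambda^e/\lim N_j$. Then:

- $\operatorname{Fitt}X(V')$ is the set of limits of elements of $\operatorname{Fitt}X_j(V')$, and it is compatible with setting $t_i=0$.
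- For $\mathfrak a=(t_1,\dots,t_g)$, the space $(X/\mathfrak aX)\otimes L$ is dual to $H^1_f(E,V')$.
- Enlarging $S$, or enlarging the conditions at $p$ by a fixed finite index, does not change the Fitting ideal after inverting $p$.

**Lemma 5.2.** *If $r$ is odd, then $\operatorname{Fitt}X(V)=0$.*

*Proof.* Let $\chi$ be a character of $\Delta_j$. By [BC11], $\mathrm{Ind}_E^F(V\otimes\chi)$ is symplectic with multiplier $\epsilon_p$. By (H1), it has a self-dual lattice. Flach's pairing [Fla90] shows that its Selmer corank is congruent modulo $2$ to the dimension of its residual Selmer group. That dimension does not depend on $\chi$, by (5.2) and because $\chi$ is trivial at $S$. So $\operatorname{Fitt}X_j(V)$ vanishes at every $\chi$. ∎

### 5.3. The first order term

Let $s\in H^1_f(E,V')$ and $s'\in H^1_f(E,V'^*(1))$, represented by cocycles unramified outside $S$. Their cup product is locally trivial. So $s\cup s'=du$ for a continuous cochain $u$ with values in $L(1)$, which we choose bilinearly. For $\gamma$ as in §5.1, put
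$$\eta(\gamma)=\langle(\gamma-1)^{-1}s(\gamma),s'(\gamma)\rangle-u(\gamma),\qquad h^{V'}_\gamma(s,s')=\eta(\gamma)+\eta(c\gamma c^{-1}).$$

**Lemma 5.3.** *Let the $i$-th direction have limiting Frobenius $\gamma_i$. There are $\kappa_i\in\mathbf Z_p^\times$, independent of $V'$, such that $\operatorname{Fitt}X(V')$ contains a non-zero scalar multiple of a series*
$$\det\Big(\sum_i\kappa_it_i\,h^{V'}_{\gamma_i}\Big)+(\text{terms of higher degree}).$$

*Proof.* Write $X=X(V')$. Let $\mu:X/\mathfrak a^2X\to\mathcal O$ be $\mathcal O$-linear. The functional $\mu(t_i\,\cdot)$ corresponds to a Selmer class $s_i$. We claim that $\sum_i\kappa_ih_{\gamma_i}(s_i,s')=0$ for all $s'$. This gives, for each $s'$, a relation in the localization $X_{\mathfrak a}$ with linear part $\sum\kappa_it_ih_{\gamma_i}(\cdot,s')$. The lemma then follows from (5.1).

Scale $s'$ so that all cochains are integral and $s'$ is locally trivial at the places of $S$ not above $p$. Fix $M$ and work modulo $p^M$. For almost all $j$, we can apply $\mu$ to the universal cocycle of $X_j$. This gives a cochain $y$ with $dy=-\sum_i\lambda_{i,j}\cup s_i$. Therefore
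$$y\cup s'-\sum_i\lambda_{i,j}\cup u_i$$
is a $2$-cocycle, where $du_i=s_i\cup s'$. The sum of its local invariants is zero.

At places in $S$ the $\lambda_{i,j}$ vanish, and $y$ and $s'$ are orthogonal. At a prime $v$ of the family, (5.2) lets us write $s_i=dm_i$. There the cocycle is cohomologous to $\sum_i\lambda_{i,j}\cup(m_i\cup s'-u_i)$. The second factors are unramified cocycles, so only the ramified $\lambda_{i,j}$ contributes. The invariant is $\kappa_{i,j}\eta(\mathrm{Fr}_v)$, for a unit $\kappa_{i,j}$ depending only on $\lambda_{i,j}$.

Conjugation acts by $-1$ on both $\lambda_{i,j}$ and $\mu_{p^M}$. So the invariant at $\bar v$ is $\kappa_{i,j}\eta(c\,\mathrm{Fr}_vc^{-1})$. Now take the limit in $j$, and then let $M$ grow. ∎

**Proposition 5.4.** *Suppose that $r$ is even.*

1. *For every small open subgroup $\Gamma'\subset\Gamma$, the set of $\gamma\in\gamma_0\Gamma'$ for which $h^V_\gamma$ and $h_\gamma^{V(-1)}$ are both perfect is open and non-empty.*
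2. *Every family can be enlarged so that there are non-zero $d_1\in\operatorname{Fitt}X(V)$ and $d_2\in\operatorname{Fitt}X(V(-1))$ with the following property. In $\widehat\Lambda$, the element $d_2$ is either a unit or a prime not dividing $d_1$.*

*Proof.* Let $\Gamma_1\subset\Gamma$ be the kernel of $V\oplus V^c$. By (H3) and weights, the six representations $V(k),V^c(k)$ with $|k|\le1$ are pairwise non-isomorphic. Let $M$ be one of them. The element $\gamma_0$ is central in $\Gamma/\Gamma_1$ and acts on $M$ by a non-trivial scalar. So $H^*(G_E/\Gamma_1,M)=0$, and Selmer classes restrict injectively to $\Gamma_1$. By semisimplicity, the image of the evaluation map
$$\Gamma_1\to\bigoplus_M\mathrm{Hom}(H^1_f(E,M),M)$$
spans the target.

For $g_1,g_2\in\Gamma_1$, replacing $\gamma$ by $\gamma[g_1,g_2]$ adds to $\eta(\gamma)$ the quantity
$$\langle s(g_1),s'(g_2)\rangle-\langle s(g_2),s'(g_1)\rangle .$$
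It changes $\eta(c\gamma c^{-1})$ by the same expression in the conjugate classes $s^c,s'^c$. The change in the pair $(h^V,h^{V(-1)})$ is thus bilinear in the evaluations of $g_1$ and $g_2$. To compute the span of these changes, we may prescribe the evaluations freely.

Support them on $V(-1)$ and $V^c(1)$ respectively. Then $h^V$ is unchanged, and $h^{V(-1)}$ changes by an arbitrary form of rank one. Next support them on $V$ and $V^c$, and identify $H^1_f(E,V^c)$ with $H^1_f(E,V)$ by conjugation. Then $h^{V(-1)}$ is unchanged. The pairing between $V$ and $V^c$ is symmetric [BC11], so $h^V$ changes by an arbitrary alternating form of rank two.

The changes therefore form a group whose span contains all pairs (alternating form, arbitrary form). A subgroup of finite index is Zariski dense in this span. Since $r$ is even, (1) follows.

For (2), add directions whose pairs $(h^V,h^{V(-1)})$ span a space containing all these pairs. Take $d_1,d_2$ from Lemma 5.3. The leading form of $d_2$ is a generic determinant, so it is constant or irreducible. At a suitable point the matrix for $V(-1)$ is zero and the matrix for $V$ is invertible. So the leading form of $d_1$ is non-zero, and it is not divisible by that of $d_2$ unless the latter is constant. ∎

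## 6. The Congruence with Tempered Periods

Fix a family in $\mathcal P$, and $\pi_0,\sigma$ as in Section 4. Choose a neat level $K$, hyperspecial outside $S$, and an integral $f\in\sigma$, spherical outside $S$, such that $P(\cdot,f)$ is non-zero on $\pi_0^K$. Let $f'\in\sigma^\vee$ be an integral multiple of the complex conjugate of $f$. By positivity,
$$\sum_\varphi P(\varphi,f)P(\varphi^\vee,f')\ne0,\tag{6.1}$$
where $\varphi$ runs over a basis of the forms of level $K$ and parameter $\Psi_0$. Dual bases are taken for the pairing given by summation over the finite double coset space.

### 6.1. An auxiliary prime

Fix $k\ge1$. Choose $\mathfrak q\in\mathcal P$ with $|\mathfrak q|\equiv1\bmod p^k$, such that its Frobenius has distinct eigenvalues $\delta_1,\dots,\delta_a$ on $\rho_D$ and $b_1,\dots,b_b$ on $\rho_B$. There are infinitely many such primes. Indeed $\gamma_0$ acts by scalars, and the Hodge–Tate weights are regular, so regular semisimple elements are dense near $\gamma_0$.

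Let $K_0\subset K$ be parahoric with $m=2a$ at the $j$-th primes of the family, and with $m=N-1$ at $\mathfrak q$. Let $K_1\subset K_0$ be the kernel of the map to $\Delta_j\times\mathbf Z/p^k$ given by the determinants of the second blocks.

Let $e$ be the product of the projectors of Lemma 3.3 and of the localization at the residual eigensystem of $\Psi_0$. Let $M_j$ be the image of $e$ on integral forms of level $K_1$. Since $K$ is neat, $M_j$ is free over $\mathcal O[\Delta_j\times\mathbf Z/p^k]$. Write $M_j(\chi,\psi)$ for its specialization at a character.

At $\mathfrak q$, let $Z$ be the central operator acting by the product of all Frobenius eigenvalues. Enlarging $\mathcal O$, put
$$Q_{\mathfrak q}=\prod_{i\ne1}(\delta_iU_{N-1}-|\mathfrak q|Z)\prod_l(b_lU_{N-1}-Z).$$
Let $\xi,\xi'$ be the products of the operators of §3.1 at all the auxiliary primes. For a parameter $Y$ of rank $2a$, define
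$$w_j(Y,\chi)=\sum_\varphi P(\xi\,Q_{\mathfrak q}e\varphi,f)\,P(\xi'\varphi^\vee,f').\tag{6.2}$$
Here $\varphi$ runs over a basis of the forms of level $K_0$, character $(\chi,\psi)$ and parameter $Y\boxplus B\chi$. The character $\psi$ is determined by $Y$.

**Lemma 6.1.** *For almost all $j$, the multiplicity of $Y\boxplus B\chi$ in $M_j(\chi,\psi)$ is independent of $j$ and $\chi$. In particular, only finitely many $Y$ occur.*

*For each of them there are $R_j,W_j\in\Lambda_j$, after a fixed extension of scalars, with $R_j(\chi)\,w_j(Y,\chi)=W_j(\chi)$ for all $\chi$. The augmentation of $R_j$ is non-zero and independent of $j$.*

*Proof.* The character $\chi$ is trivial at $S$, at $\mathfrak q$ and at all non-split places. By the multiplicity formula and Lemma 3.3(1), the multiplicity $\mu$ equals that of $Y\boxplus B$ for the empty family. By the same lemma, $M_j(1,\psi)$ has the same eigensystems, with multiplicities, as the space for the empty family.

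Choose a spherical Hecke operator $T$, independent of $j$, that separates these eigensystems. For almost all $j$, every $\chi$ is trivial at the primes involved in $T$. So $T$ acts on all the $Y\boxplus B\chi$ by the same scalar $x$.

The characteristic polynomial of $T$ on the $\psi$-part of $M_j$, over $\Lambda_j$, is therefore $(z-x)^\mu F_j(z)$. The augmentation of $R_j=F_j(x)$ is fixed and non-zero. On each $M_j(\chi,\psi)$ the operator $T$ is semisimple. Hence $F_j(T)$ is $R_j(\chi)$ times the projector onto $Y\boxplus B\chi$. This holds also when $R_j(\chi)=0$.

Now let $\Phi$ be any endomorphism of $M_j$ commuting with the group. Taking dual bases of integral forms of level $K_1$, put
$$\mathcal J(\Phi)=\sum_{\delta\in\Delta_j\times\mathbf Z/p^k}\ \sum_\varphi P(\xi\,\delta\,\Phi\,Q_{\mathfrak q}e\varphi,f)\,P(\xi'\varphi^\vee,f')\,[\delta^{-1}].\tag{6.3}$$
This is an integral element of the group ring. Its value at $(\chi,\psi)$ is the sum (6.2) taken over all forms of level $K_0$ and that character, with $\Phi$ inserted. Let $W_j$ be the $\psi$-specialization of $\mathcal J(F_j(T))$. ∎

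We define
$$w(Y)=\lim W_j\big/\lim R_j\in\widehat\Lambda .$$
The lemma applies equally with other fixed forms in place of $f,f'$, with fixed translations inserted in the periods, or with no prime $\mathfrak q$. Let $w_0$ be the series for $Y=D[2]$ formed with no prime $\mathfrak q$.

**Lemma 6.2.** *The series $w_0$ is a unit of $\widehat\Lambda$. Moreover $w(D[2])=y_{\mathfrak q}^{-1}w_0$ with $0\ne y_{\mathfrak q}\in\overline{\mathbf Z}_p$.*

*Proof.* At a prime of the family, apply Corollary 3.2 to $\pi_0$ and $\sigma$ with $Q(U)=e$. This operator has rank one by Lemma 3.3. To evaluate $E_Q$, we may represent $e$ by a polynomial that vanishes to high order at all $\alpha_I$ except the one formed by the eigenvalues of $D[2]$. Only that term of (3.1) survives. It is a unit, by $\bar b\ne\bar d$ and (4.1).

So at $\chi=1$, the $j$-th sum defining $w_0$ has valuation at most that of (6.1). Hence $w_0(0)\ne0$.

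At $\mathfrak q$, the Jacquet module shows that $ZU_{N-1}^{-1}$ acts on $\pi_{0,\mathfrak q}^{P_0}$ with simple eigenvalues $\delta_i/|\mathfrak q|$ and $b_l$. So $Q_{\mathfrak q}$ has rank one there, and $e$ fixes its image.

In (3.1), the terms that omit an eigenvalue $\delta_i$ vanish, because $\delta_i^{-1}$ is a parameter of $\sigma$. The polynomial $Q_{\mathfrak q}$ kills all the other terms except the one that omits $\delta_1/|\mathfrak q|$. After cancellation, this term is a unit times
$$\det\big(1-\delta_1|\mathfrak q|^{-1}\rho_C(\mathrm{Fr}_{\mathfrak q})\big).$$
This is a unit by (4.1). Corollary 3.2 gives the second assertion. ∎

### 6.2. Removing the non-endoscopic forms

Let $\mathbf T$ be the algebra generated by the spherical Hecke operators at split primes and by the diamond operators, acting on $M_j$. It is reduced and local. The forms $D[2]\boxplus B\chi$ define a surjection $\mathbf T\to\Lambda_j$. Let $I$ be its kernel.

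**Proposition 6.3.** *There is an integer $M$, independent of $k$ and $\mathfrak q$, with the following property. Let $F_1\in\operatorname{Fitt}X(V)$ and $F_2\in\operatorname{Fitt}X(V(-1))$, and let $F_*$ be $F_1^MF_2$ or $F_1F_2^M$. There are $\Phi_j\in\mathbf T$ such that:*

1. *their images in $\Lambda_j$ tend to $z_0F_*$, where $z_0\ne0$ is a constant independent of $k$ and $\mathfrak q$;*
2. *if $\Phi_j$ is non-zero on an eigensystem $\Psi$ in $M_j(\chi,\psi)$, then $\rho_\Psi$ contains $\rho_B\otimes\chi$.*

*Proof.* **The matrix algebra.** By (H1), the representations $\bar\rho_0=\bar\rho_B$, $\bar\rho_1=\bar\rho_D$ and $\bar\rho_2=\bar\rho_D(1)$ are absolutely irreducible and distinct. So the image $\mathcal A$ of $\mathbf T[G_E]$ in $\prod_\Psi\mathrm{End}(\rho_\Psi)$ is a generalized matrix algebra ([BC09, §1.4], [Che14, Theorem 2.22]). It has finite $\mathbf T$-modules $\mathcal A_{il}$ as entries, with $\mathcal A_{ii}=\mathbf T$ and $\mathcal A_{il}\mathcal A_{li}\subset I$ for $i\neq l$.

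Let $\{i,l,l'\}=\{0,1,2\}$. For a $\mathbf T/I$-module $Q$, the $(i,l)$ entry gives an injection
$$\mathrm{Hom}_{\mathbf T}(\mathcal A_{il}/\mathcal A_{il'}\mathcal A_{l'l},\,Q)\hookrightarrow H^1(E,\mathrm{Hom}(\rho_l,\rho_i)\otimes Q).\tag{6.4}$$
Here the $\rho_i$ are the diagonal blocks modulo $I$. The corresponding extensions are $\mathcal A$-modules [BC09, §1.5].

Take $Q$ to be the residue field. The number of auxiliary primes is fixed, so the relevant cohomology groups have bounded dimension. Products around cycles lie in the maximal ideal. By Nakayama's lemma, all the $\mathcal A_{il}$ are generated by at most $M_0$ elements, with $M_0$ independent of $j,k,\mathfrak q$.

**Local conditions.** Take $i=0$ in (6.4). The classes are unramified at $\mathfrak q$ and $\bar{\mathfrak q}$, by (5.2). Let $w\mid p$. By (d), all the $\rho_\Psi$ become semistable over one finite extension of $E_w$, with weights in one interval. Over that extension, finite $\mathcal A$-modules are subquotients of lattices in such representations.

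The classes in $H^1(E_w,V'/T')$ whose extensions have this property form a submodule. By [Liu07], a lattice whose reductions modulo all powers of $p$ have the property is semistable. So the divisible part of this submodule lies in the image of $H^1_g=H^1_f$.

Thus, after enlarging the conditions at $p$ by a fixed finite index,
$$\mathcal A_{01}/(I\mathcal A_{01}+\mathcal A_{02}\mathcal A_{21})\quad\text{and}\quad\mathcal A_{02}/(I\mathcal A_{02}+\mathcal A_{01}\mathcal A_{12})$$
are quotients of $X_j(V)$ and $X_j(V(-1))$ respectively. Choose $F_{1,j},F_{2,j}$ in their Fitting ideals, tending to $F_1,F_2$ up to a fixed power of $p$.

**Annihilators.** The image of $\mathcal A_{01}\mathcal A_{12}$ in $\mathcal A_{02}/I\mathcal A_{02}$ is a quotient of $M_0$ copies of the first module. Hence $F_{1,j}^{M_0}F_{2,j}$ lifts to $\operatorname{Fitt}_{\mathbf T}\mathcal A_{02}$. Also $F_{1,j}$ lifts to $\operatorname{Fitt}_{\mathbf T}(\mathcal A_{01}/\mathcal A_{02}\mathcal A_{21})$. The product $\Phi'_j$ of the two lifts kills $\mathcal A_{01}$ and $\mathcal A_{02}$. This treats $F_1^MF_2$ with $M=M_0+1$, and the other case is symmetric.

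If $\Phi'_j(\Psi)\ne0$, then $\rho_\Psi$ has a summand $\rho'$ with reduction $\bar\rho_B$. It is unique, hence conjugate self-dual. By Lemma 3.3, $\rho'\otimes\chi^{-1}$ is unramified outside $S$.

**Rigidity.** Let $\mathcal R$ be the ring of conjugate self-dual deformations of $\bar\rho_B$ that are unramified outside $S$ and satisfy the above condition at $p$. By [Liu07] and purity, the tangent space of $\mathcal R[1/p]$ at $\rho_B$ lies in $H^1_f(F,\mathrm{ad}\,\rho_B)$. Thorne [Tho22] proves that this group vanishes when $\rho_B$ is irreducible on $G_{E(\mu_{p^\infty})}$, as it is here.

So some element of $\mathcal R$ is non-zero at $\rho_B$ and zero at all other points of characteristic zero. The blocks $\rho'\otimes\chi^{-1}$ define a map from $\mathcal R$ to the reduced quotient of $\mathbf T$ formed by those $\Psi$ on which $\mathcal A_{01}$ and $\mathcal A_{02}$ vanish. Lift the image of our element to $\Phi''_j\in\mathbf T$, and take $\Phi_j=\Phi_j'\Phi_j''$. ∎

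### 6.3. Summing over the characters at $\mathfrak q$

Let $\mathfrak w\subset\widehat\Lambda$ be the ideal generated by the $w(Y)$, for all $k$, all $\mathfrak q$ and all **generic** $Y$.

**Proposition 6.4.** *With the notation of Proposition 6.3, $F_1^MF_2$ and $F_1F_2^M$ lie in $\mathfrak w$.*

*Proof.* A non-generic $Y$ that occurs has the form $Y'[2]$, since its reduction has just two constituents. By Lemma 3.3(2) its conductor at $\mathfrak q$ is at most one, so it is unramified there. Thus $Y\boxplus B$ occurs at level $K$.

Choose a Hecke operator that is non-zero on $\Psi_0$ and kills the other eigensystems of level $K$. Multiply $\Phi_j$ by it, and choose $\mathfrak q$ away from the primes it involves. This only changes $z_0$.

Let $\chi$ have order greater than $2a$, and suppose that $\Phi_j$ is non-zero on an eigensystem $\Psi$ in $M_j(\chi,\psi)$. Apply Lemma 2.2 to $\Psi\otimes\chi^{-1}$ and $B$, using inertia at a suitable prime of the family. We get $\Psi=Y\boxplus B\chi$, with $Y$ generic or equal to $D[2]$. Hence
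$$\mathcal J(\Phi_j)(\chi,\psi)=\sum_Y\Phi_j(Y\boxplus B\chi)\,w_j(Y,\chi).$$
By Lemma 6.1, each function $\chi\mapsto\Phi_j(Y\boxplus B\chi)$ is an integral element of the group ring.

Clear the denominators $R_j$ and pass to the limit in $j$. The characters of order greater than $2a$ are Zariski dense, so we obtain an identity of power series for each $\psi$. Now sum over $\psi$. By (6.3), the sum of the left sides is divisible by $p^k$. With Lemma 6.2 we obtain
$$z_0F_*w_0\in\mathfrak w+p^k\,\overline{\mathbf Z}_p[[t_1,\dots,t_g]].$$

The left side does not depend on $k$. For each $l$, the image of $\overline{\mathbf Z}_p[[t_1,\dots,t_g]]$ in $\widehat\Lambda/(\mathfrak w+\mathfrak a^l)$ is finitely generated and torsion-free over $\overline{\mathbf Z}_p$, hence free. Letting $k$ grow gives $z_0F_*w_0\in\mathfrak w+\mathfrak a^l$. We conclude by Krull's intersection theorem, since $z_0w_0$ is a unit. ∎

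**Corollary 6.5.** *Take a single direction attached to an element $\gamma$ for which $h^V_\gamma$ and $h_\gamma^{V(-1)}$ are perfect. For all but finitely many characters $\chi$ of $\mathbf Z_p$ of finite order, $L(\frac12,\Pi\otimes(\chi\circ\lambda_j))\ne0$ for almost all $j$.*

*Proof.* By Lemma 5.3 we may take $F_1F_2\neq0$. So $w(Y)\ne0$ for some generic $Y$. The series $\lim W_j$ has finitely many zeros. At any other $\chi$, and for almost all $j$, a representation with parameter $Y\boxplus B\chi$ has a non-zero period against $\sigma$. By (2.1),
$$L(\tfrac12,(Y\boxplus B\chi)\times(A\boxplus C))\ne0,$$
and $L(\frac12,B\chi\times A)$ is one of its factors. ∎

## 7. Proofs of Theorems 1.2 and 1.3

If $r$ is odd, Theorem 1.2 follows from Lemma 5.2. Assume from now on that $r$ is even. Proposition 5.4(1) and Corollary 6.5 give a non-vanishing twist of $\Pi$ by a character that is trivial at the non-split places. Hence $\varepsilon(\Pi)=1$, and $\theta$ is defined.

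### 7.1. Comparing the two periods

**Proposition 7.1.** *For every family in $\mathcal P$, we have $\mathfrak w\subset\theta^2\widehat\Lambda$.*

*Proof.* Fix $\mathfrak q$ and a generic $Y$ with $w(Y)\ne0$. We first find a ring class character $\chi_0$ of $p$-power order, trivial at $S$ and $\mathfrak q$ and ramified only at split places, such that
$$L(\tfrac12,\Pi\otimes\chi_0)\ne0\qquad\text{and}\qquad L(\tfrac12,Y\times A\chi_0)\ne0 .\tag{7.1}$$

Since $w(Y)\neq0$, some $\pi_1$ with parameter $Y\boxplus B\chi_1$ has a non-zero period against $\sigma$. Consider the action of $\gamma_0$ on $\rho_{\pi_1}\otimes\rho_\sigma$. On $\rho_Y\otimes\rho_A$ it is trivial, because it has order prime to $p$ and its eigenvalues reduce to $1$. On the other three summands it has no residual eigenvalue $1$, by (4.1).

By Lemma 5.1 and Proposition 5.4(1), there is $\gamma\in\Gamma$ near $\gamma_0$ that has no eigenvalue $1$ on $\rho_{\pi_1}\otimes\rho_\sigma$ and for which both pairings are perfect. Take an auxiliary direction attached to $\gamma$. By (3.2), the theta element of $\pi_1\otimes\sigma$ in this direction has non-zero constant term. So it has finitely many zeros. By (2.1) and Corollary 6.5, a suitable character $\chi_0$ of this direction satisfies (7.1).

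Return to the given family. By Definition 1.1, for almost all $j$ the character $\chi_0$ is trivial at its $j$-th primes. Also every character $\chi$ of $\Delta_j$ is trivial at the primes where $\chi_0$ ramifies. So Lemma 2.1 applies to each term of (6.2), with data independent of $j$ and $\chi$. It gives
$$w_j(Y,\chi)\,L(\tfrac12,Y\times A\chi_0)\,L(\tfrac12,\Pi\otimes\chi\chi_0)=\kappa\,\widetilde w_j(\chi)\,L(\tfrac12,Y\times A)\,L(\tfrac12,\Pi\otimes\chi).$$
Here $\widetilde w_j$ is the sum (6.2) formed with $g,g',f_1,f'_1$. By Lemma 6.1, it defines a series $\widetilde w\in\widehat\Lambda$.

Lemma 2.1 for $U(n)\times U(n+1)$ gives similarly
$$\theta_j(\chi)^2L(\tfrac12,\Pi\otimes\chi\chi_0)=\kappa'\,\widetilde\theta_j(\chi)^2L(\tfrac12,\Pi\otimes\chi).$$
Here $\widetilde\theta_j$ is a theta element for $\Pi\otimes\chi_0$, formed with vectors on which all the local functionals are non-zero. By (2.1), (3.2) and (7.1), its limit $\widetilde\theta$ has non-zero constant term.

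If $\widetilde\theta_j(\chi)\ne0$, then $L(\frac12,\Pi\otimes\chi\chi_0)\ne0$. We can then eliminate the two varying $L$-values from these equations. Clearing denominators, passing to the limit and using Zariski density, we obtain
$$\kappa'L(\tfrac12,Y\times A\chi_0)\,\widetilde\theta^{\,2}\,w(Y)=\kappa\,L(\tfrac12,Y\times A)\,\widetilde w\,\theta^2 .$$
The coefficient of $w(Y)$ is a unit of $\widehat\Lambda$. ∎

### 7.2. Proof of Theorem 1.2

The factors (3.2) for $V$ are units at primes of $\mathcal P$. Fitting ideals are compatible with setting a variable to zero. So it suffices to treat an enlargement of the family.

Choose the enlargement, and $d_1,d_2$, as in Proposition 5.4(2). By Propositions 6.4 and 7.1, in the factorial ring $\widehat\Lambda$ we have
$$\theta^2\mid d_1^Md_2\qquad\text{and}\qquad\theta^2\mid F_1d_2^M\quad\text{for every }F_1\in\operatorname{Fitt}X(V).$$
If $d_2$ is a unit, we are done. Otherwise $d_2$ is a prime that divides $d_1^Md_2$ exactly once. It therefore cannot divide $\theta$. The second divisibility now gives $\theta^2\mid F_1$. ∎

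### 7.3. Proofs of Theorem 1.3 and Corollary 1.4

We have shown that $\varepsilon(\Pi)=1$. Take a direction attached to an element $\gamma$ from Proposition 5.4(1). By Lemma 5.3, $\operatorname{Fitt}X(V)$ contains a series of order exactly $r$. Theorem 1.2 gives $\theta\ne0$ and $2\operatorname{ord}\theta\le r$. The assertion on twists is Corollary 6.5.

If $r=0$, then $\theta(0)\ne0$. By (3.2) the period $P(\varphi,f)$ is non-zero, and by (2.1) so is $L(\frac12,\Pi)$. The second assertion of Corollary 1.4 is the contrapositive of the first assertion of Theorem 1.3. ∎
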